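\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Tb}{T_{\mathrm{bif}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title[Equidistribution of parabolic bifurcation loci]{Equidistribution of parabolic bifurcation loci\\ at the optimal exponential rate}
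\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F46; Secondary 37F44, 32U40}
\keywords{parabolic bifurcation locus, bifurcation current, multiplier polynomial,
quantitative equidistribution, holomorphic index, quadratic differential}

\begin{abstract}
We show that the parabolic bifurcation hypersurfaces of period $n$ in the space of rational functions of degree $d>1$ converge to the bifurcation current at the speed $d^{-n}$, up to a power of $n$. The same holds for their intersections in every codimension, down to the maps with $2d-2$ parabolic cycles, and for polynomials. For the roots of the hyperbolic components of the Mandelbrot set this solves a problem pointed out by Okuyama, and there the exponential rate is best possible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The bifurcation locus of a holomorphic family of rational functions is usually a fractal set. It is nevertheless the closure of countably many hypersurfaces, on each of which some periodic points collide and a cycle becomes parabolic. It also carries a canonical positive closed current, which comes from potential theory. One would like to know how fast these hypersurfaces approximate this current when the period grows.

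The problem is already delicate for the family
\[
 P_t(z)=z^2+t,\qquad t\in\bC .
\]
The Mandelbrot set $\mathcal C_2$ has about $2^{n-1}$ hyperbolic components of period $n$. Each has a center, where the multiplier of the attracting cycle vanishes, and a root, where this multiplier reaches $1$. The centers equidistribute towards the harmonic measure of $\mathcal C_2$ (Levin \cite{Levin90}). The error is $O((n2^{-n})^{1/2})$ for $C^1$ test functions (Favre--Rivera-Letelier \cite{FRL}) and $O(n2^{-n})$ for $C^2$ test functions (Gauthier--Vigny \cite{GV}), if all periods dividing $n$ are counted. The roots have the same limit distribution (Bassanelli--Berteloot \cite{BB11}). In his extension of the discriminant formulas of Morton--Vivaldi \cite{MV} to rational functions, Okuyama \cite[\S1 and Figure 1]{Oku} pointed out that no nontrivial speed was known for the roots, nor for the difference between the roots and the centers.

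In higher dimensional parameter spaces, the harmonic measure is replaced by the bifurcation current $\Tb$ of DeMarco \cite{DeMarco} and by its powers \cite{BB07}. For polynomials, the hypersurfaces defined by a cycle of any fixed multiplier converge to $\Tb$ (\cite{BB11,Gauthier}; on polynomial families see also \cite{BG} and the recent preprint \cite{Oku26}). For rational functions, and in all codimensions, Gauthier--Okuyama--Vigny \cite{GOV} obtained the speed $n^2d^{-n}$ after \emph{averaging} the multipliers over circles, as in \cite{BB09}. They obtained the same speed for centers. For prescribed attracting multipliers they obtained a speed of order roughly $d^{-n/2}$, with a constant that blows up at the unit circle. For prescribed indifferent multipliers, the results of \cite{GV,GOV} give convergence along sparse sequences of periods and outside a pluripolar set of multipliers. They do not decide the parabolic case.

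Our aim is to prove that parabolic parameters equidistribute at the same exponential rate $d^{-n}$ as centers, in every degree and every codimension. Two difficulties have to be overcome.

First, moving the multiplier from $0$ to $1$ changes the potential by the sum of $\log|1-\lambda^{-1}|$ over the multipliers $\lambda$ of period $n$. The sum of $|\lambda|^{-1}$ can be exponentially large, so cancellation is needed. We obtain it by localizing the holomorphic index formula.

Second, a parabolic parameter lies on the boundary of a hyperbolic component, conceivably at the end of a long and extremely thin arm. We exclude such arms by a \L ojasiewicz-type inequality for multipliers, whose exponent is controlled polynomially in the periods. This inequality is a quantitative form of the transversality arguments of Epstein \cite{Epstein} and Levin \cite{Levin11}, and it remains valid when periodic points are about to collide.

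\subsection*{Organization of the paper}
Section \ref{sec:main} fixes notation and states Theorems \ref{th:main}, \ref{th:trace} and \ref{th:loj} and two corollaries. Section \ref{sec:background} collects the known results that we use. Theorems \ref{th:trace} and \ref{th:loj} are proved in Sections \ref{sec:trace} and \ref{sec:loj}, and Theorem \ref{th:main} is deduced from them in Section \ref{sec:proofmain}. Section \ref{sec:quad} returns to quadratic polynomials and shows that the exponential rate is sharp.

\section{Main results}\label{sec:main}

\subsection{The parameter spaces and the bifurcation current}
Fix an integer $d>1$. Throughout, $\Lambda$ is either the complex manifold $\Rat_d$ of rational functions of degree $d$ on $\bP^1=\bP^1(\bC)$, or the space $\Poly_d\cong\bC^{d-1}$ of monic centered polynomials of degree $d$. The dimension of the corresponding moduli space is $\nu=2d-2$ in the first case and $\nu=d-1$ in the second. We fix a Hermitian metric on $\Lambda$.

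Let $L(f)$ be the Lyapunov exponent of $f$ for its measure of maximal entropy. The function $L$ is continuous and plurisubharmonic on $\Lambda$, and $\Tb:=dd^cL$. We normalize $dd^c$ so that $dd^c\log|h|=[h=0]$ for a holomorphic function $h$.

\subsection{Multiplier polynomials and parabolic hypersurfaces}
We follow the notation of \cite{Oku}, except that sets of periodic points are always counted with multiplicity. Thus $\Fix(f^n)$ is an effective divisor of degree $d^n+1$. With $\mu$ the M\"obius function,
\begin{equation}\label{eq:mobius}
 \Fix^{**}(f^n):=\sum_{m\mid n}\mu(n/m)\Fix(f^m)
\end{equation}
is an effective divisor contained in $\Fix(f^n)$, of degree $d_n\asymp d^n$. The multiplier polynomial $p_n^{**}(w;f)$ is a regular function of $(w,f)$ satisfying
\[
 p_n^{**}(w;f)^n=\prod_{z\in\Fix^{**}(f^n)}\bigl((f^n)'(z)-w\bigr)
\]
(see \cite[\S4.1, \S4.5]{Silverman}). Let $\Per_n(w)$ be the divisor of $p_n^{**}(w;\cdot)$ on $\Lambda$, and $[\Per_n(w)]$ its current of integration.

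For $w\neq1$, a map lies on $\Per_n(w)$ if and only if it has a cycle of exact period $n$ and multiplier $w$. It lies on $\Per_n(1)$ if and only if it has a cycle of some exact period $\ell\mid n$ whose multiplier is a primitive $(n/\ell)$-th root of unity. We call $\Per_n(1)$ the \emph{$n$-th parabolic bifurcation hypersurface}.

\begin{definition}
Periods $n_1<\dots<n_k$ and multipliers $w_1,\dots,w_k$ are \emph{admissible} if $e^{-n_j}\le|w_j|\le1$ for every $j$, and
\begin{equation}\label{eq:NR}
 |w_i-\zeta|+|w_j-1|\ge e^{-n_j}
 \quad\text{whenever } n_i\mid n_j,\ \ \zeta^{n_j/n_i}=1,\ \ \zeta\ne1 .
\end{equation}
\end{definition}

Some condition like \eqref{eq:NR} is necessary, because for instance $\Per_n(-1)\subset\Per_{2n}(1)$. The condition is empty if $k=1$, or if no period divides another. It holds for all $n_1<\dots<n_k$ when $w_1=\dots=w_k=1$.

\subsection{Main results}
Our principal result is the following.

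\begin{mainth}\label{th:main}
For every compact set $K\subset\Lambda$ there is $C>0$ with the following property. Let $1\le k\le\nu$, and let $n_1<\dots<n_k$ and $w_1,\dots,w_k$ be admissible. Then the hypersurfaces $\Per_{n_j}(w_j)$ intersect properly, and
\[
 \biggl|\biggl\langle\frac{[\Per_{n_1}(w_1)]\wedge\dots\wedge[\Per_{n_k}(w_k)]}{d_{n_1}\cdots d_{n_k}}-\Tb^k,\ \Psi\biggr\rangle\biggr|
 \le C\,\frac{n_1^{5k+1}}{d^{n_1}}\,\|\Psi\|_{C^2}
\]
for every $C^2$ form $\Psi$ of complementary bidegree supported in $K$. In particular, this holds for the parabolic bifurcation hypersurfaces of any $k$ distinct periods.
\end{mainth}

For $\Lambda=\Rat_d$, $k=2d-2$ and $w_j=1$, the theorem says that the conjugacy classes with $2d-2$ parabolic cycles equidistribute towards the bifurcation measure at this speed. Indeed, $\Rat_d$ is locally the product of an orbifold chart of the moduli space with an open subset of $\mathrm{PSL}_2(\bC)$, and all the currents above are pulled back from the first factor.

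The theorem also applies to each factor in Okuyama's decomposition of the discriminant $D_n^{**}$ of the $n$-th dynatomic polynomial. For $\ell\mid n$ with $\ell<n$, the divisor $[\Delta_{n,\ell}=0]$ is the sum of $[\Per_\ell(\zeta)]$ over the primitive $(n/\ell)$-th roots of unity $\zeta$. By \cite[Corollary 1]{Oku},
\begin{equation}\label{eq:Oku}
 [\Per_n(1)]=\sum_{\ell\mid n}[\Delta_{n,\ell}=0],\qquad
 [D_n^{**}=0]=n[\Per_n(1)]-\sum_{\ell\mid n,\ \ell<n}\ell\,[\Delta_{n,\ell}=0].
\end{equation}
Put $d_{n,\ell}:=\varphi(n/\ell)d_\ell$ for $\ell<n$, where $\varphi$ is Euler's function, and $d_{n,n}:=d_n-\sum_{\ell\mid n,\,\ell<n}d_{n,\ell}$.

\begin{maincoro}\label{co:factors}
On $\Rat_d$, for every $n\in\bN$ and every $\ell\mid n$,
\[
 [\Delta_{n,\ell}=0]=d_{n,\ell}\Tb+O(n^6),\qquad
 [D_n^{**}=0]=\Bigl(nd_n-\sum_{m\mid n,\ m<n}m\,d_{n,m}\Bigr)\Tb+O(n^7).
\]
The errors are measured against forms of $C^2$ norm at most $1$ supported in a fixed compact set.
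\end{maincoro}

For a hyperbolic component $H$ of the Mandelbrot set, let $t_H:\overline\bD\to\overline H$ be the inverse of the multiplier map. Its center is $t_H(0)$ and its root is $t_H(1)$. Let $\mu_{\mathcal C_2}$ be the harmonic measure of $\mathcal C_2$.

\begin{maincoro}\label{co:mandel}
There is $C>0$ such that for every $n\ge2$, every $\phi\in C^2_c(\bC)$ and every $w$ with $|w|=1$,
\[
 \biggl|\frac2{d_n}\sum_H\phi(t_H(w))-\int\phi\,d\mu_{\mathcal C_2}\biggr|
 +\biggl|\frac2{d_n}\sum_H\bigl(\phi(t_H(w))-\phi(t_H(0))\bigr)\biggr|
 \le C\,\frac{n^6}{2^n}\,\|\phi\|_{C^2},
\]
where $H$ runs over the $d_n/2$ components of period $n$. If $w=1$, if $\phi(t)=\re t$ near $\mathcal C_2$, and if $n\ge3$ is squarefree, then the first term equals $1/d_n$.
\end{maincoro}

Theorem \ref{th:main} rests on two estimates for individual maps, which answer the two difficulties described in Section \ref{sec:intro}.

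\begin{mainth}\label{th:trace}
Put $R:=100$. For every compact set $K\subset\Rat_d$ there is $C>0$ such that for all $f\in K$ and $n\in\bN$, the multipliers $\lambda_z=(f^n)'(z)$, $z\in\Fix(f^n)$, satisfy
\begin{equation}\label{eq:three}
 \#\{z:|\lambda_z|<R\}\le Cn^2,\qquad
 \sum_{|\lambda_z|\ge R}\frac1{|\lambda_z|^2}\le Cn^2,\qquad
 \biggl|\sum_{|\lambda_z|\ge R}\frac1{\lambda_z}\biggr|\le Cn^2 .
\end{equation}
Moreover, for $|w|\le1$ and $0<\delta\le1/2$,
\begin{equation}\label{eq:approx}
 \biggl|\int_0^{2\pi}\log\bigl|p_n^{**}(w+\delta e^{i\theta};f)\bigr|\frac{d\theta}{2\pi}-d_nL(f)\biggr|
 \le Cn\Bigl(n+\log\frac1\delta\Bigr).
\end{equation}
\end{mainth}

The first two bounds in \eqref{eq:three} are related to the estimates for bunches of periodic orbits of polynomials in \cite{BMS,Przytycki}. The second uses the disjointness of inverse branches, in the manner of Lyubich \cite{Lyubich}. The third is the cancellation that we need.

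\begin{mainth}\label{th:loj}
For every compact set $K\subset\Lambda$ there is $C>0$ with the following property. Let $f\in K$ have attracting cycles of exact periods $n_1<\dots<n_k$ and multipliers $\lambda_1,\dots,\lambda_k$, where $0<|\lambda_j|\le e^{-s}$ and $0<s\le1$. Let $N$ be a common multiple of the $n_j$, and assume that
\begin{equation}\label{eq:NR2}
 |\lambda_i-\zeta|+|\lambda_j-1|\ge e^{-2N}
 \quad\text{whenever } n_i\mid n_j,\ \ \zeta^{n_j/n_i}=1,\ \ \zeta\ne1 .
\end{equation}
Regard the $\lambda_j$ as holomorphic functions near $f$ in $\Lambda$. Then for every $a\in\bC^k$,
\[
 \max_j|a_j|\le e^{CN^4}\,s^{-1+1/(CN)}\,\Bigl\|\sum_{j=1}^ka_j\,d\log\lambda_j\Bigr\|_{T_f^*\Lambda}.
\]
\end{mainth}

The usual comparison of masses gives this inequality with the factor $Cs^{-1}$. What matters is that the factor in Theorem \ref{th:loj} is integrable at $s=0$.

\begin{remark}
We have not tried to optimize the powers of $n$. Theorem \ref{th:loj} uses all the tangent directions of $\Lambda$ and the fact that the cycles attract. For this reason Theorem \ref{th:main} makes no claim about arbitrary subfamilies, or about $|w_j|>1$.
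\end{remark}

\section{Background}\label{sec:background}

\subsection{Conventions}
The letters $C$ and $c$, and the constants implied by $O(\cdot)$, denote positive numbers depending only on $d$ and $K$. They may change from line to line. The chordal metric $[z,w]$ on $\bP^1$ has diameter $1$, and $M\ge2$ is a Lipschitz constant in this metric for all $f\in K$. A \emph{coordinate centered at $x$} is the standard coordinate after a rotation of $\bP^1$ taking $x$ to $0$. We write $D(z,r)$ for Euclidean discs and $dA$ for Lebesgue measure.

\subsection{Complex dynamics}\label{sec:known}
We use the following known results.
\begin{enumerate}
\item[(D1)] A map $f\in\Lambda$ has at most $\nu$ nonrepelling cycles, not counting $\infty$ when $\Lambda=\Poly_d$ (\cite{Douady,Shishikura}).
\item[(D2)] If all the multiplier polynomials are constant on an irreducible positive dimensional quasi-projective subvariety of the moduli space, then it consists of Latt\`es maps (\cite{McMullen}). All cycles of a Latt\`es map are repelling.
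\item[(D3)] The function $L$ is locally H\"older continuous (\cite{BB07}).
\item[(D4)] For $f\in K$ and $n\in\bN$,
\[
 \biggl|\frac1n\sum_{z\in\Fix^{**}(f^n)}\log^+|(f^n)'(z)|-d_nL(f)\biggr|\le Cn^2 .
\]
This is \cite[Theorem 3.1]{GOV} with $r=1$, since $\sum_{m\mid n}m^2\le2n^2$.
\item[(D5)] The degree of $\Per_n(w)$ is at most $Cd_n$, uniformly in $w$ (\cite[\S2.4]{GOV}).
\end{enumerate}

\subsection{Intersections of currents}\label{sec:currents}
If divisors intersect properly, then the wedge product of their currents is their intersection cycle. It depends continuously on their defining functions \cite[\S12, \S16]{Chirka}.

Let $U\Subset U'$ be coordinate balls, and let $S$ be a positive closed current on $U'$ of mass at most $C$. Let $u_i,v_i$ be continuous plurisubharmonic functions on $U'$, bounded in modulus by $C$. Integration by parts and the Chern--Levine--Nirenberg inequality \cite[Chapter III]{Demailly} give
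\begin{equation}\label{eq:CLN}
 \Bigl|\Bigl\langle S\wedge\Bigl(\bigwedge_idd^cu_i-\bigwedge_idd^cv_i\Bigr),\Psi\Bigr\rangle\Bigr|
 \le C\max_i\sup_{U'}|u_i-v_i|\cdot\|\Psi\|_{C^2}
\end{equation}
for $\Psi$ supported in $U$.

\subsection{Quadratic differentials}\label{sec:qd}
The material of this subsection is that of \cite{Epstein,Levin11}. A meromorphic quadratic differential $q=q(z)dz^2$ defines an area form $|q|$. Its push-forward $f_*q$ is the sum of its pull-backs by the branches of $f^{-1}$, so $|f_*q|\le f_*|q|$. If $q$ vanishes to order at least $e-1$ at a point where $f$ has local degree $e$, then that point contributes no pole to $f_*q$. The product of $q$ with a vector field is a $1$-form. The residue of $q$ at a simple pole is therefore a cotangent vector.

Let $O$ be an attracting cycle of multiplier $\lambda\neq0$. If $\xi$ is a linearizing coordinate at each point of $O$, then $(d\xi/\xi)^2$ is invariant under $f$ near $O$. For a variation $\dot f$ of $f$, put $\tau:=(Df)^{-1}\dot f$. Then
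\begin{equation}\label{eq:variation}
 d\log\lambda(\dot f)=\sum_{x\in O}\res_x\bigl(\tau\cdot(d\xi/\xi)^2\bigr).
\end{equation}
Indeed, $f$ is linear in these coordinates, and both sides are the sum of the numbers $\tau'(0)$.

\section{Proof of Theorem \ref{th:trace}}\label{sec:trace}

\subsection{}
Put $F:=f^n$. As $F$ is not homotopic to the identity, it sends some point to its antipode. Conjugating by a rotation, which does not change $M$, we assume that $F(\infty)=0$. With $B:=2M^n$ we have $|F(z)|\le1$ for $|z|\ge B$, so all the fixed points lie in $D(0,B)$. Let $V$ consist of $0$ and the finite critical values of $F$. Then $\#V\le2dn$.

Suppose that $|z|,|F(z)|\le4B$. The Lipschitz bound gives $|F|\le8B$ on a disc of radius $e^{-Cn}$ about $z$, and Cauchy's inequality gives $|F''|\le e^{Cn}$ on half of that disc. Hence there is $\rho_0=e^{-Cn}$ such that, if also $|F'(z)|\ge1/2$, the local inverse of $F$ at $z$ extends holomorphically to $D(F(z),\rho_0)$. Define
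\[
 \rho(z):=\max\{\dist(z,V),\rho_0\}.
\]
On a disc which avoids $V$, every inverse branch of $F$ exists and omits $\infty$. We conclude that
\begin{equation}\label{eq:branch}
 \begin{gathered}
 \text{if }|z|,|F(z)|\le4B\text{ and }|F'(z)|\ge\tfrac12,\text{ then the local inverse of $F$ at $z$}\\
 \text{is holomorphic and univalent on }D\bigl(F(z),\rho(F(z))\bigr).
 \end{gathered}
\end{equation}
The function $\rho$ is $1$-Lipschitz, $\rho(z)\le\max\{|z|,\rho_0\}$, and
\begin{equation}\label{eq:area}
 \int_{D(0,4B)}\frac{dA}{\rho^2}\le\sum_{v\in V}\int_{D(0,4B)}\frac{dA(z)}{\max\{|z-v|,\rho_0\}^2}\le Cn^2 .
\end{equation}

\subsection{}
We first prove the second bound in \eqref{eq:three}. For a fixed point $z$ with $|\lambda_z|\ge R$, let $g_z$ be the inverse branch given by \eqref{eq:branch}. Koebe's distortion theorem gives
\[
 \frac4{27|\lambda_z|}\le|g_z'|\le\frac{12}{|\lambda_z|}\le\frac18\quad\text{on }D(z,\rho(z)/2).
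\]
Fix $y\in\bC$, and consider those $z$ for which $|z-y|\le\rho(y)/10$. The disc $D_y:=D(y,\rho(y)/5)$ lies in $D(z,\rho(z)/2)$. The map $g_z$ is a contraction of $D_y$ into itself, so $z$ is its only fixed point there. Distinct points $z$ thus give distinct inverse branches on $D_y$, and these have disjoint images. Comparing areas, we obtain
\[
 \sum_{|\lambda_z|\ge R,\ |z-y|\le\rho(y)/10}|\lambda_z|^{-2}\le(27/4)^2 .
\]
Integrate this against $\rho(y)^{-2}dA(y)$ on $D(0,4B)$. A given $z$ is counted for all $y\in D(z,\rho(z)/11)$, which has measure at least $c$. The second bound in \eqref{eq:three} now follows from \eqref{eq:area}.

\subsection{}
Next we prove the other two bounds. Put $\Phi(z):=F(z)-z$, and
\begin{align*}
 E&:=\{z:|z|\le2B,\ |\Phi(z)|\le\rho(z)/4,\ 1/2\le|F'(z)|\le R\},\\
 E'&:=\{z\in E:|\Phi(z)|\ge\rho(z)/8\ \text{ or }\ |\Phi'(z)|\ge1/4\}.
\end{align*}
Let $z\in E$. Then $\rho(F(z))\ge3\rho(z)/4$. By \eqref{eq:branch} and Koebe's one-quarter theorem, $F$ maps $D(z,\rho(z)/(6R))$ into $D(F(z),3\rho(z)/4)$. Hence $|\Phi|\le2\rho(z)$ on the former disc. By Cauchy's inequalities there is an absolute constant $\kappa\in(0,1)$ such that
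\begin{equation}\label{eq:local}
 |\Phi''|\le\frac C{\rho(z)},\qquad|\Phi'-\Phi'(z)|\le\frac18,\qquad|\Phi-\Phi(z)|\le\frac{\rho(z)}{16}
 \qquad\text{on }D(z,\kappa\rho(z)).
\end{equation}

If $z\in E'$, then on this disc either $|\Phi|\ge\rho(z)/16$, or $|\Phi(u)-\Phi(u')|\ge|u-u'|/8$ for all $u,u'$. In both cases $\Phi$ has at most one zero in the disc, counted with multiplicity, and the integral of $1/|\Phi|$ over the disc is at most $C\rho(z)$. Choose a maximal set of points $z\in E'$ for which the discs $D(z,\kappa\rho(z)/4)$ are disjoint. It has at most $Cn^2$ elements by \eqref{eq:area}, and the corresponding discs $D(z,\kappa\rho(z))$ cover $E'$. Therefore
\begin{equation}\label{eq:Eprime}
 \#(\Fix(F)\cap E')\le Cn^2\qquad\text{and}\qquad\int_{E'}\frac{dA}{\rho\,|\Phi|}\le Cn^2 .
\end{equation}

Let $\eta:[0,\infty]\to[0,1]$ be equal to $1$ on $[0,1/2]$, equal to $0$ on $[1,\infty]$, and affine in between. We cut out the region where $F$ is close to the identity by means of
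\[
 \chi:=\eta(4|\Phi|/\rho)\,\eta(2|\Phi'|).
\]
This function is Lipschitz and is supported in $E$; note that $|\Phi|>\rho/4$ for $|z|\ge2B$. It equals $1$ near every multiple zero of $\Phi$. Its gradient vanishes almost everywhere outside $E'$, and is at most $C/\rho$ by \eqref{eq:local}. For $h=1$ and for $h=\Phi'$, the Cauchy--Pompeiu formula and \eqref{eq:Eprime} give
\begin{equation}\label{eq:stokes}
 \biggl|\sum_{z\in\Phi^{-1}(0)}\chi(z)\res_z\frac h\Phi\biggr|
 =\frac1\pi\biggl|\int_\bC\frac{\partial\chi}{\partial\bar z}\,\frac h\Phi\,dA\biggr|\le Cn^2 .
\end{equation}

Taking $h=\Phi'$, we see that at most $Cn^2$ fixed points, counted with multiplicity, have $|\lambda_z-1|\le1/4$. At most $(2d-2)n$ have $|\lambda_z|<1/2$, by (D1). All the other fixed points with $|\lambda_z|<R$ lie in $E'$. This proves the first bound in \eqref{eq:three}.

Since $\Phi(z)\sim-z$ at infinity, the residues of $1/\Phi$ in $\bC$ add up to $-1$. Subtracting \eqref{eq:stokes} with $h=1$, we obtain
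\[
 \biggl|\sum_{|\lambda_z-1|>1/4}\frac{1-\chi(z)}{\lambda_z-1}\biggr|\le Cn^2 .
\]
There are at most $Cn^2$ terms with $|\lambda_z|<R$, and each has modulus at most $4$. Every other term equals $1/(\lambda_z-1)=\lambda_z^{-1}+O(|\lambda_z|^{-2})$. This proves the third bound in \eqref{eq:three}.

\subsection{}
The bounds \eqref{eq:three} also hold with $\Fix^{**}(f^n)$ in place of $\Fix(f^n)$. This is clear for the first two. For the third we use \eqref{eq:mobius}. If $m\mid n$ and $m<n$, then $(f^n)'=((f^m)')^{n/m}$ on $\Fix(f^m)$ with $n/m\ge2$. The contribution of $m$ is thus at most
\[
 \sum_{z\in\Fix(f^m)}\min\{1,|(f^m)'(z)|^{-2}\}\le Cm^2,
\]
and $\sum_{m\mid n}m^2\le2n^2$.

The integral in \eqref{eq:approx} equals $\frac1n\sum_{z\in\Fix^{**}(f^n)}\log\max\{|\lambda_z-w|,\delta\}$, and
\[
 \log\max\{|\lambda-w|,\delta\}-\log^+|\lambda|=
 \begin{cases}
 -\re(w/\lambda)+O(|\lambda|^{-2})&\text{if }|\lambda|\ge R,\\
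 O(\log(1/\delta))&\text{if }|\lambda|<R.
 \end{cases}
\]
Summing over $\Fix^{**}(f^n)$ and using (D4), we obtain \eqref{eq:approx}. \qed

\section{Proof of Theorem \ref{th:loj}}\label{sec:loj}

Let $O_1,\dots,O_k$ be the cycles and let $X$ be their union, so that $\#X\le CN$. We assume $a\ne0$, and put
\[
 s_j:=-\log|\lambda_j|\ge s,\qquad \omega:=\sum_ja_j\,d\log\lambda_j .
\]
The covector $\omega$ vanishes along conjugacy classes, and $\Poly_d$ is transverse to the affine conjugacy classes in the space of all polynomials of degree $d$. In the polynomial case we may therefore compute $\|\omega\|$ in this larger space, at the cost of a bounded factor.

\subsection{An almost invariant quadratic differential}
In the rational case, let $\mathcal R$ be the critical divisor of $f$. In the polynomial case, let $\mathcal R$ be the finite part of the critical divisor minus $[\infty]$. The map $\dot f\mapsto\tau=(Df)^{-1}\dot f$ identifies the tangent space at $f$ with the space of meromorphic vector fields $\tau$ such that $\Div\tau\ge-\mathcal R$. Its dimension is $b:=\deg\mathcal R+3$.

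Choose a set $Z$ of $b$ noncritical points such that
\begin{itemize}
\item the $2b$ points of $Z\cup f(Z)$, together with $\infty$ in the polynomial case, are at mutual distance at least $c$;
\item the distance from $Z$ to $X$ is at least $c/N$.
\end{itemize}
The first condition can be met by compactness of $K$, and the second by a small further displacement. In the polynomial case the distance from $\infty$ to $X$ is also at least $c$.

The line bundle of quadratic differentials with divisor at least $\mathcal R-Z$ has degree $-4+b-\deg\mathcal R=-1$, so it has no cohomology. Hence there is a unique meromorphic quadratic differential $q$ on $\bP^1$ such that
\[
 q-a_j(d\xi/\xi)^2\ \text{ is holomorphic near }O_j\text{ for each }j,\qquad
 \Div q\ge\mathcal R-Z\ \text{ outside }X .
\]
By \eqref{eq:variation} and the residue theorem,
\[
 \omega(\dot f)=-\sum_{z\in Z}\res_z(\tau q).
\]
The values of $\dot f$ on $Z$ can be prescribed arbitrarily, and by compactness they are realized with $\|\dot f\|\le C\max_Z|\dot f|$. Thus the residues of $q$ on $Z$, and those of $f_*q$ on $f(Z)$ which they produce, are at most $C\|\omega\|$.

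By Subsection \ref{sec:qd}, the polar parts along $X$ cancel in $q-f_*q$, and the critical points in the positive part of $\mathcal R$ create no pole. So $q-f_*q$ has at most simple poles on $Z\cup f(Z)$, and at $\infty$ in the polynomial case, and no others. A nonzero quadratic differential has at least four poles, so the residues on $Z\cup f(Z)$ determine $q-f_*q$. By compactness again,
\begin{equation}\label{eq:eps}
 \varepsilon:=\int_{\bP^1}|q-f_*q|\le C\|\omega\| .
\end{equation}

Let $\Pi$ be the divisor $2X+Z$, plus $[\infty]$ in the polynomial case. Write $|q|(z)$ for the density of $|q|$ with respect to spherical area. Multiplying $a$ by a constant, we normalize
\[
 \sup_{z\in\bP^1}|q|(z)\prod_{y\in\Pi}[z,y]=1 .
\]
The function under the supremum is a constant multiple of $\prod_{y\in\Div q+\Pi}[z,y]$, and the constant is then at least $1$. As $\deg\Pi\le CN$, for $0<r\le1/2$ we obtain
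\begin{equation}\label{eq:size}
 \begin{aligned}
 |q|(z)&\le r^{-CN}&&\text{at distance at least $r$ from }\Pi,\\
 |q|(z)&\ge r^{CN}&&\text{at distance at least $r$ from $\Pi$ and from the zeros of }q .
 \end{aligned}
\end{equation}

\subsection{Comparison of masses}
This step follows \cite{Epstein}. Let $U$ be a union of small linearizing discs around $X$ with $f(U)\subset U$. Then
\[
 \int_{\bP^1\setminus U}f_*|q|=\int_{\bP^1\setminus U}|q|-\int_{f^{-1}(U)\setminus U}|q| .
\]
As $U$ shrinks, the last integral is at least $2\pi\sum_j|a_j|s_j-o(1)$. Subtracting $\int_{\bP^1\setminus U}|f_*q|$ from both sides, we obtain
\begin{equation}\label{eq:mass}
 \int_{\bP^1}\bigl(f_*|q|-|f_*q|\bigr)+2\pi\sum_j|a_j|s_j\le\varepsilon .
\end{equation}

Put $\Gamma:=e^{C_1N}$ and $\beta:=1/(C_2N)$. Here $C_1$ is a sufficiently large constant, and $C_2\ge2$ will be fixed in Subsection \ref{sec:end}. Fix an index $j$. By \eqref{eq:eps}, and since $s_j\ge s$, it suffices to prove that
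\begin{equation}\label{eq:goal}
 |a_j|\le e^{CN^4}s_j^{-1+\beta}\,\varepsilon .
\end{equation}
If $s_j^\beta\ge\Gamma^{-3}$, this follows from \eqref{eq:mass}. \emph{From now on we assume that $s_j^\beta<\Gamma^{-3}$.}

\subsection{The local picture}\label{sec:localpic}
Put $F:=f^N$ and $r_0:=\Gamma^{-2}$. We work in a coordinate centered at a point of $O_j$, and write $\Phi(z):=F(z)-z$.

Let $G=f^i$ with $i\le N$ and $|G(0)|\le r_0$. By the Lipschitz bound, $G$ is bounded by $1$ on $D(0,cM^{-N})$. For $C_1$ large, Cauchy's inequality gives
\begin{equation}\label{eq:affine}
 |G'-G'(0)|\le1/\Gamma\quad\text{on }D(0,2r_0).
\end{equation}
We also have $1-1/\Gamma<|F'(0)|<1$. Hence $F$ is injective on $D(0,2r_0)$, and it changes distances there by a factor in $[1-2/\Gamma,1+2/\Gamma]$.

The poles of $q$ in $D(0,2r_0)$ belong to $X$. They are fixed by $F$ and their polar parts are invariant. By injectivity, $F^*q-q$ is therefore holomorphic on $D(0,r_0)$. Choose a circle $|z|=r$, with $r_0/2<r<r_0$, at distance at least $cr_0/N$ from $X$. Its image under $F$ also stays at distance at least $cr_0/N$ from $X$. By \eqref{eq:size} and the maximum principle,
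\begin{equation}\label{eq:defect}
 |(F^*q)(z)-q(z)|\le e^{CN^2}\quad\text{on }D(0,r_0/2).
\end{equation}

Call a radius $\rho\le\Gamma^{-3}$ \emph{good} if the annulus $\{\rho/\Gamma\le|z|\le\rho\Gamma\}$ contains no zero of $\Phi$ and no zero or pole of $q$. By Theorem \ref{th:trace}, $\Phi$ has at most $CN^2$ zeros in $D(0,2r_0)$. The differential $q$ has at most $CN$ zeros and poles. By the pigeonhole principle,
\begin{equation}\label{eq:good}
 \text{for every }\rho_*\le\Gamma^{-3}\text{ there is a good radius in }[e^{-CN^3}\rho_*,\rho_*].
\end{equation}

Let $\rho$ be good. Let $m\ge1$ be the number of zeros of $\Phi$ in $D(0,\rho)$, and let $m'$ be the number of zeros minus the number of poles of $q$ there, all with multiplicity. Then $|m'|\le CN$. Expanding the logarithmic derivatives of the rational functions $\Phi(z)$ and $q(z)$ in partial fractions, we find
\begin{equation}\label{eq:monomial}
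 \frac{z\Phi'(z)}{\Phi(z)}=m+O\Bigl(\frac{d^N}\Gamma\Bigr),\qquad
 \frac{zq'(z)}{q(z)}=m'+O\Bigl(\frac N\Gamma\Bigr)\qquad\text{for }\frac\rho2\le|z|\le2\rho .
\end{equation}
The constants in error terms with denominator $\Gamma$ do not depend on $C_1$, so these terms are as small as we wish.

In particular, $|\Phi|$ varies by a factor at most $2$ on the circle $|z|=\rho$. Likewise $|q(z)|$ varies by a factor $1+O(N/\Gamma)$ on the thin annulus
\[
 A_\rho:=\{z:\bigl||z|-\rho\bigr|\le2\rho/\Gamma\}.
\]
As $F$ maps the circle into $A_\rho$,
\begin{equation}\label{eq:neutral}
 |q/F^*q|\ge0.9\quad\text{on }|z|=\rho .
\end{equation}

\begin{lemma}\label{lem:cluster}
If $\rho$ is good and $m\ge2$, then $m'+2m\ge2$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of zeros of $\Phi$ in $D(0,\rho)$. It lies in $D(0,\rho/\Gamma)$. The poles of $q$ in $D(0,\rho)$ are at most double and lie in $X\cap Y$. It therefore suffices to show that $Y\not\subset X$. Suppose that $Y\subset X$. Attracting fixed points are simple, so $\#Y=m\ge2$.

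The group $\bZ/N\bZ$ acts through $f$ on the fixed points of $F$. If $f^i(Y)$ meets $Y$, where $0\le i\le N$, then $f^i(Y)\subset D(0,\rho)$ by the Lipschitz bound, and so $f^i(Y)=Y$. Let $g\mid N$ generate the stabilizer of $Y$, and put $G:=f^g$. The period of every point of $Y$ is a multiple of $g$.

If $G$ fixed every point of $Y$, then all these points would have period $g$. They would lie on one cycle, because the $n_i$ are distinct. They would then form one orbit of the stabilizer, which contradicts $\#Y\ge2$.

Thus some $y\in Y$ has exact period $p\ge2$ under $G$. Put $\delta_i:=G^{i+1}(y)-G^i(y)\ne0$. By \eqref{eq:affine}, each ratio $\delta_{i+1}/\delta_i$ is within $1/\Gamma$ of $G'(0)$. The product of $p$ consecutive ratios is $1$. Hence
\[
 G'(0)=\zeta+O(1/\Gamma)\quad\text{for some }\zeta\text{ with }\zeta^p=1 .
\]
If $\zeta=1$, then $\delta_i/\delta_0=1+O(N/\Gamma)$ for $i<p$, which contradicts $\sum_{i<p}\delta_i=0$. So $\zeta\ne1$, and $|G'(0)-1|\ge1/N$.

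On $|z|=\rho$ we have $|G(z)-G'(0)z|\le2\rho/\Gamma<\rho/N$. By Rouch\'e's theorem, $G$ has a fixed point in $D(0,\rho)$. This point belongs to $Y\subset X$, has exact period $g$ under $f$, and has multiplier $\zeta+O(1/\Gamma)$. The point $y\in X$ has exact period $gp$ and multiplier $1+O(N/\Gamma)$. For $C_1$ large this contradicts \eqref{eq:NR2}.
\end{proof}

\subsection{A lower bound for $\varepsilon$}
We claim that
\begin{equation}\label{eq:lower}
 \varepsilon\ge e^{-CN^4}.
\end{equation}
The idea is that if $\varepsilon$ were smaller, $f^*q$ would be close to $d\cdot q$, as for a Latt\`es map. This is incompatible with \eqref{eq:neutral}.

Consider the rational function $\psi:=q/f^*q$, which has degree at most $CN$. For generic $z$,
\[
 \frac{f_*q}q(z)=\sum_{f(y)=z}\psi(y),\qquad\frac{f_*|q|}{|q|}(z)=\sum_{f(y)=z}|\psi(y)| .
\]
Every complex number $u$ satisfies $|u|-\re u\le2|1-u|$. Thus \eqref{eq:eps} and \eqref{eq:mass} give
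\begin{gather}
 \int\Bigl(\sum_{f(y)=z}|\psi(y)|-1\Bigr)^+|q|\le2\varepsilon,\label{eq:psione}\\
 \int(1-\cos\arg\psi)\,|q|=\int\sum_{f(y)=z}\bigl(|\psi(y)|-\re\psi(y)\bigr)\,|q|\le3\varepsilon .\label{eq:psitwo}
\end{gather}

By \eqref{eq:good} there is a good radius $\rho\ge e^{-CN^3}$. Let $S$ consist of the points of $\Pi$, the zeros of $q$, the preimages of all these points under $f$, and the critical points. Then $\#S\le CN$, and $S$ contains the zeros and poles of $\psi$. Put $r:=\rho/\Gamma$, and let $\Sigma$ be the set of points at distance at least $r$ from $S$. By \eqref{eq:size}, $|q|(z)\ge r^{CN}$ on $\Sigma$.

We first find $y_1\in\Sigma$ with $|\psi(y_1)|\ge0.9$. For $i<N$, the factorization $F=f^{N-i}\circ f^i$ shows that $f^i$ contracts distances in $D(0,r_0)$ by a factor at most $CM^N$. The points $z$ of the circle $|z|=\rho$ with $f^i(z)\notin\Sigma$ for some $i<N$ therefore form a set of length at most $CN^2M^Nr<\rho$. Take a point $z$ of the circle outside this set. By \eqref{eq:neutral},
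\[
 \prod_{i<N}|\psi(f^i(z))|=|q/F^*q|(z)\ge0.9,
\]
and one of the points $f^i(z)$ can serve as $y_1$.

Next, the points $z\in\Sigma$ with $f^{-1}(z)\subset\Sigma$ fill at least half of the sphere. If $\sum_{f(y)=z}|\psi(y)|>1.2$ for almost all of them, then \eqref{eq:psione} gives $\varepsilon\ge r^{CN}$, and \eqref{eq:lower} holds. Otherwise, as $d\ge2$, there is $y_2\in\Sigma$ with $|\psi(y_2)|\le0.6$. We now assume this.

The set $\Sigma$ contains a disc of radius $c/N$. Take a coordinate $u$ centered at the center of this disc. Write $\psi$ as a positive multiple of $Q_1/Q_2$, where $Q_1,Q_2$ are polynomials normalized so that $|Q_i(u)|(1+|u|^2)^{-(\deg\psi)/2}$ is the product of the chordal distances from $u$ to the zeros ($i=1$) or to the poles ($i=2$) of $\psi$. These products lie in $[r^{CN},1]$ on $\Sigma$. Put
\[
 W(u,v):=Q_1(u)\overline{Q_2}(v)-Q_2(u)\overline{Q_1}(v),
\]
where the bars conjugate the coefficients. Then
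\[
 |W(u,\bar u)|^2=4|Q_1Q_2|^2\sin^2\arg\psi\le8|Q_1Q_2|^2(1-\cos\arg\psi).
\]
By \eqref{eq:psitwo}, the $L^2$ norm of $W(u,\bar u)$ on a square of side $c/N$ centered at $0$ is at most $r^{-CN}\sqrt\varepsilon$.

The function $W(u,\bar u)$ is a polynomial of degree at most $CN$ in the real and imaginary parts of $u$. Expanding it in Legendre polynomials on the square, we see that the coefficients of $W$ are at most $(CN)^{CN}$ times this norm. Hence they are at most $r^{-CN}\sqrt\varepsilon$. It follows that
\[
 \frac12\le\biggl|\frac{\psi(y_1)}{\overline{\psi(y_2)}}-1\biggr|
 =\frac{|W(y_1,\bar y_2)|}{|Q_2(y_1)Q_1(y_2)|}\le r^{-CN}\sqrt\varepsilon,
\]
by continuity if $y_1$ or $y_2$ is infinite. As $r\ge e^{-CN^3}$, this proves \eqref{eq:lower}.

\subsection{End of the proof}\label{sec:end}
By \eqref{eq:good}, choose a good radius $\rho$ with $e^{-CN^3}s_j^\beta\le\rho\le s_j^\beta$. Put $D:=D(0,\rho)$.

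Suppose first that $m=1$. Then $z^2q(z)$ is holomorphic on $\overline D$ and takes the value $a_j$ at $0$. By \eqref{eq:size}, there is a constant $C_3\ge1$, independent of $C_2$, such that
\[
 |a_j|\le\rho^{-C_3N}\le e^{CN^4}s_j^{-C_3/C_2}.
\]
We fix $C_2:=2C_3$. Then $|a_j|\le e^{CN^4}s_j^{-1/2}\le e^{CN^4}s_j^{-1+\beta}$.

Suppose now that $m\ge2$. As $\Phi$ has two zeros in $D$, counted with multiplicity, \eqref{eq:affine} gives $|\Phi'|\le2/\Gamma$ on $\overline D$. Hence $h:=\max_{\partial D}|\Phi|\le2\rho/\Gamma$. On $\partial D$, \eqref{eq:monomial} gives
\[
 \log\frac{F^*q}q=\log\frac{q(z+\Phi(z))}{q(z)}+2\log(1+\Phi'(z))
 =\frac{\Phi(z)}z\Bigl(m'+2m+O\Bigl(\frac{d^N}\Gamma\Bigr)\Bigr).
\]
The right side is $O(d^N/\Gamma)$, and $m'+2m\ge2$ by Lemma \ref{lem:cluster}. So $|F^*q/q-1|\ge|\Phi|/\rho$ on $\partial D$. Together with \eqref{eq:defect}, this yields
\begin{equation}\label{eq:boundary}
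 h\cdot\max_{z\in A_\rho}|q(z)|\le e^{CN^2}\rho .
\end{equation}

Let $U$ be a union of small linearizing discs around $X\cap D$, so that $F(U)\subset U\subset D\cap F(D)$. As $F$ is injective, $\int_{D\setminus U}|F^*q|=\int_{F(D)\setminus F(U)}|q|$. Therefore
\[
 \int_{U\setminus F(U)}|q|\le\int_D|F^*q-q|+\int_{D\setminus F(D)}|q| .
\]
As $U$ shrinks, the left side is at least $2\pi|a_j|s_j-o(1)$. The set $D\setminus F(D)$ lies in $\{\rho-h\le|z|\le\rho\}\subset A_\rho$. By \eqref{eq:defect} and \eqref{eq:boundary}, the right side is at most $e^{CN^2}\rho^2$. Hence $|a_j|\le e^{CN^2}s_j^{-1+2\beta}$.

In both cases $|a_j|\le e^{CN^4}s_j^{-1+\beta}$. Combined with \eqref{eq:lower}, this is \eqref{eq:goal}. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:proofmain}

\subsection{}\label{sec:proper}
We first claim that the intersection is proper. A map in $\bigcap_j\Per_{n_j}(w_j)$ has a nonrepelling cycle for each $j$, and these $k$ cycles are distinct. Indeed, suppose that one cycle, of period $\ell$ and multiplier $\zeta$, serves for two indices $i<j$. Then $\ell\le n_i<n_j$, so $w_j=1$ and $\zeta$ has order $n_j/\ell$. If $\ell<n_i$, then $\zeta$ also has order $n_i/\ell$, which is absurd. If $\ell=n_i$, then $w_i=\zeta$, which contradicts \eqref{eq:NR}.

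It now suffices to prove the following. Let $\mathcal V$ be an irreducible quasi-projective subvariety of the moduli space. Suppose that each of its points has at least $k\ge1$ cycles with multipliers in a fixed finite set $\Xi\subset\overline\bD\setminus\{0\}$. Then $\dim\mathcal V+k\le\nu$.

For $\dim\mathcal V=0$ this is (D1). If $\dim\mathcal V>0$, then by (D2) some multiplier polynomial $p_m^{**}$ is not constant on $\mathcal V$. For all but finitely many $u\in\bD\setminus(\Xi\cup\{0\})$, the set $\mathcal V\cap\Per_m(u)$ is a nonempty hypersurface of $\mathcal V$. On it there are at least $k+1$ cycles with multipliers in $\Xi\cup\{u\}$. The claim follows by induction on $\dim\mathcal V$.

The same argument applies to any subfamily of the hypersurfaces. It also applies when the $w_j$ are replaced by arbitrary points $u_j\in\bD\setminus\{0\}$. In all these cases, (D5) and B\'ezout's inequality show that
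\begin{equation}\label{eq:massbound}
 \bigwedge_{i\le l}\frac{[\Per_{n_i}(u_i)]}{d_{n_i}}\quad\text{has mass at most $C$ on a fixed neighborhood of }K .
\end{equation}

\subsection{}
Fix $j\le k$. Put $N:=n_1\cdots n_j$ and $s:=\exp(-C_*N^5)$, where $C_*$ is a large constant. For $i\le j$ define
\[
 S_i:=\frac{[\Per_{n_i}(w_i)]}{d_{n_i}},\qquad
 \widetilde S_i:=\frac1{d_{n_i}}\int_{|v|=1}\Bigl[\Per_{n_i}\Bigl(e^{-s}w_i\bigl(1+\tfrac s4v\bigr)\Bigr)\Bigr]\frac{|dv|}{2\pi}.
\]
Write $S_{\le l}:=S_1\wedge\dots\wedge S_l$ and $\widetilde S_{\le l}:=\widetilde S_1\wedge\dots\wedge\widetilde S_l$, both equal to $1$ for $l=0$. We claim that for $l\le j$ and every $C^1$ form $\Theta$ supported in $K$,
\begin{equation}\label{eq:move}
 \bigl|\langle S_{\le l}-\widetilde S_{\le l},\Theta\rangle\bigr|\le e^{CN^4}s^{1/(CN)}\|\Theta\|_{C^1},
\end{equation}
where $C$ does not depend on $C_*$.

Every point of the circle used in $\widetilde S_i$ has the form $w_ie^{-\sigma_i}$ with $|\sigma_i-s|\le s/3$. Fix such numbers $\sigma_1,\dots,\sigma_l$. For $0\le t\le1$ put
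\[
 \gamma_i(t):=w_ie^{-t\sigma_i},\qquad
 I(t):=\Bigl\langle\bigwedge_{i\le l}\frac{[\Per_{n_i}(\gamma_i(t))]}{d_{n_i}},\Theta\Bigr\rangle .
\]
The function $I$ is continuous on $[0,1]$, by Subsections \ref{sec:currents} and \ref{sec:proper}. By Fubini's theorem, it suffices to bound $|I(1)-I(0)|$ by the right side of \eqref{eq:move}.

Let $\mathcal X$ be the manifold of maps in $\Lambda$ with marked attracting cycles of exact periods $n_1,\dots,n_l$. The projection $\pi:\mathcal X\to\Lambda$ is a local biholomorphism. Let $\boldsymbol\lambda:\mathcal X\to\bD^l$ be the multiplier map. Then $(\pi,\boldsymbol\lambda):\mathcal X\to\Lambda\times\bD^l$ is proper.

For $t>0$ we have $0<|\gamma_i(t)|\le e^{-ts/2}$ and $|\gamma_i(t)-w_i|\le2s$. For $C_*$ large, \eqref{eq:NR} thus implies \eqref{eq:NR2} for the multipliers $\gamma_i(t)$. By Theorem \ref{th:loj}, $\boldsymbol\lambda$ is a submersion at the points of $\boldsymbol\lambda^{-1}(\gamma(t))$ lying over $K$. Hence
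\[
 I(t)=\frac1{d_{n_1}\cdots d_{n_l}}\int_{\boldsymbol\lambda^{-1}(\gamma(t))}\pi^*\Theta .
\]
Let $\mathbf v$ be the lift of $\gamma'(t)$ of smallest norm. Since $|(\log\gamma_i)'|\le2s$, Theorem \ref{th:loj} gives, by duality,
\[
 \|\mathbf v\|\le e^{CN^4}\,s\,(ts)^{-1+1/(CN)}\quad\text{over }K .
\]
The derivative of the fiber integral with respect to $t$ is the fiber integral of the contraction of $d\pi^*\Theta$ with $\mathbf v$. By \eqref{eq:massbound},
\[
 |I'(t)|\le e^{CN^4}s^{1/(CN)}\,t^{-1+1/(CN)}\|\Theta\|_{C^1}.
\]
Integration over $(0,1]$ proves \eqref{eq:move}.

\subsection{}
By a partition of unity we may assume that $\Psi$ is supported in a small coordinate ball. Let $\alpha$ be a H\"older exponent of $L$ on a larger ball, as in (D3). Convolution at the scale $cd^{-n_j/\alpha}$ gives a smooth plurisubharmonic function $L_j$ such that, with $T_j:=dd^cL_j$,
\[
 |L_j-L|\le Cd^{-n_j},\qquad\|T_j\|_{C^1}\le e^{Cn_j}.
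\]
Apply \eqref{eq:approx} with the center $e^{-s}w_j$ and the radius $\delta=se^{-s}|w_j|/4$. We have $\log(1/\delta)\le CN^5\le Cn_j^{5k}$. So $\widetilde S_j$ has a continuous potential which is uniformly within $Ce_j$ of $L$, where
\[
 e_j:=n_j^{5k+1}d^{-n_j}.
\]

Write $S\approx S'$ if $|\langle S-S',\Psi\rangle|\le Ce_j\|\Psi\|_{C^2}$. Then
\begin{align*}
 S_{\le j}\wedge\Tb^{k-j}&\approx S_{\le j}\wedge T_j^{k-j}\approx\widetilde S_{\le j}\wedge T_j^{k-j}\approx\widetilde S_{\le j-1}\wedge T_j^{k-j+1}\\
 &\approx S_{\le j-1}\wedge T_j^{k-j+1}\approx S_{\le j-1}\wedge\Tb^{k-j+1}.
\end{align*}
The first, third and fifth steps follow from \eqref{eq:CLN} and \eqref{eq:massbound}. The second and fourth follow from \eqref{eq:move}, applied to $\Theta=T_j^{k-j}\wedge\Psi$ and to $\Theta=T_j^{k-j+1}\wedge\Psi$. Indeed $\|\Theta\|_{C^1}\le e^{CN}\|\Psi\|_{C^1}$, while $s^{1/(CN)}=\exp(-C_*N^4/C)$, and $C_*$ is as large as we wish.

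Summing over $j=1,\dots,k$, we obtain
\[
 |\langle S_{\le k}-\Tb^k,\Psi\rangle|\le C\sum_{j=1}^ke_j\,\|\Psi\|_{C^2}\le Ce_1\|\Psi\|_{C^2}.
\]
This completes the proof of Theorem \ref{th:main}. \qed

\begin{proof}[Proof of Corollary \ref{co:factors}]
For $\ell<n$, Theorem \ref{th:main} with $k=1$ gives
\[
 [\Delta_{n,\ell}=0]=d_{n,\ell}\Tb+O(\varphi(n/\ell)\ell^6).
\]
It also gives $[\Per_n(1)]=d_n\Tb+O(n^6)$. Since $\sum_{\ell\mid n}\varphi(n/\ell)\ell^6=O(n^6)$, the remaining assertions follow from \eqref{eq:Oku}.
\end{proof}

\section{A computation in $\Poly_2$}\label{sec:quad}

We finish with the proof of Corollary \ref{co:mandel}.

\subsection{The upper bound}
For the family $P_t(z)=z^2+t$ we have $\Tb=\frac12\mu_{\mathcal C_2}$. The multiplier map of each hyperbolic component is a conformal isomorphism onto $\bD$, and it extends to a homeomorphism of the closures \cite{DH}. Hence for $n\ge2$,
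\[
 [\Per_n(w)]=\sum_H\delta_{t_H(w)}
\]
when $|w|<1$, and by continuity also when $|w|=1$. All these measures are supported in $\mathcal C_2$, so we may cut $\phi$ off outside a fixed disc. Theorem \ref{th:main} with $k=1$ now bounds the first term in Corollary \ref{co:mandel}.

By the theorem of Gauthier--Vigny recalled in Section \ref{sec:intro} and M\"obius inversion, the centers of exact period $n$ equidistribute with error $O(n^22^{-n})\|\phi\|_{C^2}$. The bound for the second term follows.

\subsection{Sharpness}
As $t\to\infty$, every multiplier $\lambda$ of period $n\ge2$ satisfies $|\lambda|\sim|4t|^{n/2}$. For fixed $n$ we therefore have
\[
 \frac{p_n^{**}(1;P_t)}{p_n^{**}(0;P_t)}=\prod_{\text{cycles}}\Bigl(1-\frac1\lambda\Bigr)=1+O_n(|t|^{-n/2}).
\]
If $n\ge3$, the coefficient of $1/t$ in this expansion vanishes. This means that
\[
 \sum_Ht_H(1)=\sum_Ht_H(0).
\]

The zeros of the polynomial $P_t^m(0)$ are simple, and they are the centers of period dividing $m$. Their sum is $-2^{m-2}$ for $m\ge2$, and $0$ for $m=1$. M\"obius inversion gives
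\[
 \frac2{d_n}\sum_Ht_H(1)=-\frac12+\frac{\mu(n)}{d_n}\qquad(n\ge3).
\]
For example, $d_3=6$, and the three roots $-7/4$ and $(-1\pm3\sqrt{-3})/8$ of period $3$ add up to $-2$.

Letting $n\to\infty$, we find $\int t\,d\mu_{\mathcal C_2}=-1/2$. The error for the test function $\re t$ is thus exactly $\mu(n)/d_n$. This completes the proof of Corollary \ref{co:mandel}, and shows that the factor $2^{-n}$ there cannot be replaced by a smaller exponential. \qed

\end{document}
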